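\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}

\title{\bfseries The Optimal Pass--Approximation Trade-off\\ for Streaming Submodular Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how well the Submodular Cover problem can be approximated in $p$ passes over a stream of $m$ elements, when a $1-\eps$ fraction of the target utility must be reached. For every $p\ge1$ and every $\eps\in(0,1)$, the optimal ratio in small memory is exactly $p(\eps^{-1/p}-1)$. Thresholding attains it with memory independent of $m$. We prove that any smaller ratio requires $\Omega(m^{1/p})$ bits, even for explicit coverage functions and with unlimited computation. The exponent $1/p$ is sharp: a new algorithm beats the ratio by storing $O(m^{1/p})$ elements, and it is optimal up to an absolute constant for larger polynomial memory.

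As a consequence, $1-(p/(p+1))^p$ is the optimal $p$-pass ratio for monotone submodular maximization under a cardinality constraint. This was known only for $p=1$. We also show that a semi-streaming $O(\log n)$-approximation of Set Cover needs $\Omega(\log n)$ passes, which is tight.
\end{abstract}

\section{Introduction}

In the \emph{Streaming Submodular Cover} (SSC) problem, $m$ elements arrive in arbitrary order, and we look for a smallest subset whose utility under a monotone submodular function reaches a target $Q$. The resources are the memory and the number of passes over the stream.

The problem was introduced by Norouzi-Fard, Bazzi, El Halabi, Bogunovic, Hsieh and Cevher~\cite{NBE16}. They showed that one pass and sublinear memory give no useful guarantee if the target must be met in full. Their main theorem is a one-pass algorithm that reaches utility $(1-\eps)Q$ with at most $2/\eps$ times the optimal number of elements, and they remark that the constant $2$ can be lowered towards $1$. Offline, the greedy algorithm achieves the ratio $\ln(1/\eps)$. We ask exactly how much of this exponential gap each additional pass removes.

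\subsection{Our Contribution}

For integers $1\le r\le p$ and $\eps\in(0,1)$, define
\begin{equation}\label{eq:beta}
\beta_p=p\,(\eps^{-1/p}-1),\qquad
\beta_{p,r}=\frac rp\,\beta_p+\Big(1-\frac rp\Big)\ln\frac1\eps .
\end{equation}
Our main result is that \emph{$\beta_p$ is the optimal ratio for $p$ passes in small memory}, for every $p$ and $\eps$ and including the constant. The upper bound is a routine adaptation of known threshold algorithms. The new part is the unconditional lower bound, Theorem~\ref{thm:exact}: every ratio below $\beta_p$ requires $\Omega(m^{1/p})$ bits.

One might expect the true memory requirement to be $\Omega(m)$, as it is for one pass. We show that this is false for every $p\ge2$, by an algorithm that combines thresholding with reweighted sampling (Theorem~\ref{thm:alg}(b)). A second lower bound (Theorem~\ref{thm:all}) matches this algorithm up to an absolute constant. Ignoring factors that depend only on $p$, $\eps$ and the size of the optimum, we obtain the following picture.
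\begin{center}
\begin{tabular}{l|l}
Memory $m^\gamma$ & Optimal ratio in $p$ passes\\ \hline
$0<\gamma<1/p$ & exactly $\beta_p$\\
$1/(r+1)<\gamma<1/r$, where $1\le r<p$ & between $\beta_{p,r}/50$ and $\beta_{p,r}$, hence below $\beta_p$
\end{tabular}
\end{center}
The hard instances are explicit set systems, so they also give tight bounds for submodular maximization and for Set Cover (Section~\ref{sec:apps}).

\subsection{Related work}

For monotone submodular maximization with a cardinality bound $k$, Badanidiyuru et al.~\cite{BMKK14} approach the ratio $1/2$ in one pass, and Feldman, Norouzi-Fard, Svensson and Zenklusen~\cite{FNSZ23} proved this optimal. Their coverage functions are the starting point of our main construction. With $p$ passes, Norouzi-Fard et al.~\cite{NTM18} approach $1-(p/(p+1))^p$, while McGregor and Vu~\cite{MV19} rule out ratios above $1-1/\ee$. The closest multi-pass lower bound is due to Hajiaghayi, Mittal and Monemizadeh~\cite{HMM26}: algorithms with $k^2/2^{64p}$ bits and polynomially many queries cannot reach $1-1/\ee-1/(20000p)$. For two passes this left the interval from $5/9$ to about $0.632$. We show that $5/9$ is the answer.

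\paragraph{Streaming set cover and partial cover.}
Building on Emek and Ros\'en~\cite{ER16}, Chakrabarti and Wirth~\cite{CW16} gave a $p$-pass semi-streaming $(p+1)n^{1/(p+1)}$-approximation for Set Cover on $n$ points, and a lower bound of $0.99\,n^{1/(p+1)}/(p+1)^2$. For partial covers they showed that the ratio is of order $\min\{n^{1/(p+1)},\eps^{-1/p}\}$, again with a gap of about $p^3$. Assadi and Sundaresan~\cite{AS26} proved that an $\alpha$-approximation of Set Cover needs space $\widetilde\Omega(\frac m\alpha(\frac n\alpha)^{1/p})$, in a range of parameters with $p\ll\log n/\log\log n$. Our second construction adapts the chains of shrinking sets used in these two papers. Crawford~\cite{Cra23} studied SSC for non-monotone functions.

\paragraph{Distributed submodular optimization.}
Kumar et al.~\cite{KMVV15} and Barbosa et al.~\cite{BENW16} run greedy on a sample and then collect the elements that would have changed its choices. Our algorithm uses this idea together with Clarkson's reweighting~\cite{Cla95}.

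\section{Problem Statement}

\paragraph{Preliminaries.}
We write $[k]=\{1,\dots,k\}$. Let $V$ be a ground set of $m$ elements, let $f:2^V\to\mathbb R_{\ge0}$ satisfy $f(\emptyset)=0$, and call $\Delta(e|S)=f(S\cup\{e\})-f(S)$ the \emph{gain} of $e$. We assume that $f$ is monotone and submodular, that is, $\Delta(e|S)\ge\Delta(e|S')\ge0$ whenever $S\subseteq S'$. Given $0<Q\le f(V)$, let $S^*$ be a smallest set with $f(S^*)\ge Q$, and let $k^*=|S^*|$. Every $S\subseteq V$ then satisfies
\begin{equation}\label{eq:deficit}
Q-f(S)\le\sum_{e\in S^*}\Delta(e|S).
\end{equation}

\paragraph{Streaming Submodular Cover.}
The algorithm is given $m$, $Q$, $\eps$ and an integer $K\ge k^*$, and reads $V$ in $p$ passes. The bound $K$ plays the role of the memory budget in~\cite{NBE16}.

\begin{definition}
An algorithm is a \emph{$(1-\eps,\beta)$-approximation} if, with probability at least $2/3$, it returns a set $S$ with $f(S)\ge(1-\eps)Q$ and $|S|\le\beta k^*+2$.
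\end{definition}

The additive term absorbs rounding, and allowing it only strengthens the lower bounds.

\paragraph{Memory.}
Our algorithm evaluates $f$ only on sets of stored elements together with the arriving one, and we count its memory in elements. The lower bounds allow much more. There, each element is an explicitly given subset of $[n]$, and $f(S)$ is the size of the union. The algorithm keeps $M\ge1$ arbitrary bits between arrivals, knows its position in the stream, and has unlimited computation and free random bits. From its final state it only has to name the positions of the chosen sets. The order is the same in every pass. Storing an element costs $O(n+\log m)$ bits in this model.

\section{A multi-pass streaming submodular cover algorithm}

Throughout, $q=\eps^{-1/p}$, so that $\beta_{p,r}=r(q-1)+(p-r)\ln q$ and $\beta_{p,p}=\beta_p$.

Algorithm~\ref{alg} takes a parameter $r\in[p]$ and a finite set of guesses $\kappa>0$, each with an integer capacity $B_\kappa$. For each guess it grows a set $S_\kappa$ using the thresholds $\tau_{\kappa,i}=Q/(\kappa q^{i-1})$. We call $S_\kappa$ \emph{open} while $|S_\kappa|<B_\kappa$ and $f(S_\kappa)<(1-\eps)Q$. Pass $i$ consists of a \emph{scan} of the stream, followed by a \emph{greedy phase} on a sample $R_i$ drawn during the scan.

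An element $e\in V$ is \emph{missed} in pass $i$ if, for some $\kappa$, either
\begin{itemize}
\item at some step of greedy phase $i$, its gain was larger than that of the element added to $S_\kappa$, or
\item at the end of that phase, $S_\kappa$ was open and $\Delta(e|S_\kappa)\ge\tau_{\kappa,i+1}$.
\end{itemize}
Let $\ell_i(e)$ be the number of passes before pass $i$ in which $e$ was missed. We keep each $S_\kappa$ as a list that records when each element was added, so $\ell_i(e)$ can be recomputed when $e$ arrives. The sampling probability is
\[
\sigma_i(e)=w^{\ell_i(e)-r},\qquad\text{where } w=m^{1/(r+1)}.
\]
A sampled element is not missed in that pass. Hence, for $r<p$, no element is missed more than $r$ times, and $\sigma_i(e)\le1$.

\begin{algorithm}[ht]
\caption{Thresholding with reweighted samples}\label{alg}
\begin{algorithmic}[1]
\State $S_\kappa\gets\emptyset$ for every guess $\kappa$
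\For{$i=1,\dots,p$}
  \State $R_i\gets\emptyset$
  \For{each element $e$ of the stream}\Comment{scan}
    \State add $e$ to every open $S_\kappa$ with $\Delta(e|S_\kappa)\ge\tau_{\kappa,i}$
    \State if $r<p$, put $e$ in $R_i$ independently with probability $\sigma_i(e)$
  \EndFor
  \For{each guess $\kappa$}\Comment{greedy phase}
    \While{$S_\kappa$ is open and some $e\in R_i$ has $\Delta(e|S_\kappa)\ge\tau_{\kappa,i+1}$}
      \State add to $S_\kappa$ the element of $R_i$ of largest gain, breaking ties by position
    \EndWhile
  \EndFor
  \State discard $R_i$
\EndFor
\State \Return a smallest $S_\kappa$ with $f(S_\kappa)\ge(1-\eps)Q$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:alg}
Let $p\ge1$ and $\eps\in(0,1)$. With suitable guesses and capacities, Algorithm~\ref{alg} has the following guarantees.
\begin{enumerate}
\item[(a)] For $r=p$ and any $\delta\in(0,1]$, it is deterministic, stores $O((1+\beta_p)K/\delta)$ elements, and returns $S$ with $f(S)\ge(1-\eps)Q$ and $|S|\le\lceil(1+\delta)\beta_pk^*\rceil$. With $O((1+\beta_p)K^2)$ stored elements, the bound becomes $|S|\le\lceil\beta_pk^*\rceil$.
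\item[(b)] For $1\le r<p$, it gives a $(1-\eps,\beta_{p,r})$-approximation that stores $O\big(pq(1+\beta_{p,r})K^2\,m^{1/(r+1)}\big)$ elements.
\end{enumerate}
\end{theorem}

Part (a) is the covering version of the threshold algorithms of~\cite{CW16,NTM18}. Both parts are proved in the next section.

\section{Theoretical Bounds}

\paragraph{Lower bounds.}
The following two theorems are proved in Section~\ref{sec:lb}. Both hold for coverage functions on $n=O(k\log m)$ points with $Q=n$, where the implied constant depends on $p$, $\eps$ and $\beta$.

\begin{theorem}[Main theorem]\label{thm:exact}
Fix $p\ge1$, $\eps\in(0,1)$ and $0<\beta<p(\eps^{-1/p}-1)$. For all sufficiently large $k$ and all $m$, every $p$-pass $(1-\eps,\beta)$-approximation for streams of length $m$ with $K=k$ uses at least
\[
\frac{(m/k)^{1/p}}{100\,k^2p^3}\quad\text{bits.}
\]
\end{theorem}

\begin{theorem}\label{thm:all}
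Fix $1\le r\le p$, $\eps\in(0,1)$ and $0<\beta\le\beta_{p,r}/50$. For all sufficiently large $k$ and all $m$, every $p$-pass $(1-\eps,\beta)$-approximation for streams of length $m$ with $K=k$ uses at least $(m/k)^{1/r}/(100\,k^2p^3)$ bits.
\end{theorem}

\paragraph{Analysis of the algorithm.}
In each pass, an optimal element is charged $q-1$ if it is missed and only $\ln q$ otherwise.

\begin{lemma}\label{lem:size}
Consider any execution of Algorithm~\ref{alg}. Let $k\ge k^*$ and $a_1,\dots,a_p\in[0,k]$ be reals such that at most $a_i$ elements of $S^*$ are missed in pass $i$. Let $\kappa$ be a guess with $\kappa\ge\kappa^*:=k+a_p(q-1)$, and put
\[
J=\kappa-\kappa^*+\sum_{i=1}^p\big(a_i(q-1)+(k-a_i)\ln q\big).
\]
If $B_\kappa\ge J$, then at the end $f(S_\kappa)\ge(1-\eps)Q$ and $|S_\kappa|\le\lceil J\rceil$.
\end{lemma}

\begin{proof}
Write $S=S_\kappa$ and $\tau_i=\tau_{\kappa,i}$, and call $y=Q-f(S)$ the deficit. Set $y_0=Q$ and $y_i=a_i\tau_i+(k-a_i)\tau_{i+1}$. Then
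\[
y_0\ge k\tau_1\ge y_1\ge k\tau_2\ge\dots\ge k\tau_p\ge y_p,\qquad y_p=\eps Q\kappa^*/\kappa\le\eps Q .
\]
If $S$ is open after scan $i$, then all gains are below $\tau_i$ from that moment on. A step of greedy phase $i$ has some gain $x\in[\tau_{i+1},\tau_i)$, and at that step every element that is not missed has gain at most $x$. By~\eqref{eq:deficit}, the deficit before the step satisfies
\begin{equation}\label{eq:step}
y\le a_i\tau_i+(k-a_i)x\le k\tau_i .
\end{equation}
In the same way, $y\le y_i$ if $S$ is open at the end of greedy phase $i$. In particular, $S$ is not open when the algorithm ends.

Define a positive nondecreasing function $g$ on $(y_p,Q]$ by
\[
g(y)=\tau_i\ \text{ on }(k\tau_i,y_{i-1}],\qquad
g(y)=\frac{y-a_i\tau_i}{k-a_i}\ \text{ on }(y_i,k\tau_i]\qquad(i\in[p]).
\]
The second interval is empty if $a_i=k$. We claim that an element added at deficit $y$ has gain at least $g(y)$. In scan $i$ we have $y\le y_{i-1}$, so $g(y)\le\tau_i$. In greedy phase $i$, either $y\le y_i$ and $g(y)\le\tau_{i+1}$, or $y>y_i$ and~\eqref{eq:step} gives $x\ge g(y)$. This proves the claim. Moreover,
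\[
\int_{y_p}^Q\frac{dy}{g(y)}=(\kappa-k)+\sum_{i=1}^{p-1}a_i(q-1)+\sum_{i=1}^p(k-a_i)\ln q=J .
\]
Since $g$ is nondecreasing, an addition that leaves the deficit above $\eps Q$ consumes at least $1$ from this integral. Hence $|S|<J\le B_\kappa$ as long as the deficit exceeds $\eps Q$. So $S$ stops being open by reaching utility $(1-\eps)Q$, and it then has at most $\lceil J\rceil$ elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
(a) Use the guesses $\kappa=qk$ with capacities $\lceil\beta_pk\rceil$, where $k$ ranges over the powers of $1+\delta$ in $[1,(1+\delta)K]$, or over $[K]$ for the second statement. Apply Lemma~\ref{lem:size} to the least such $k\ge k^*$, with all $a_i=k$. Then $J=\beta_pk$. The memory is the sum of the capacities.

(b) Use the guesses $1,\dots,\lceil qK\rceil$, each with capacity $\lceil\beta_{p,r}K\rceil+1$. Apply Lemma~\ref{lem:size} with $k=k^*$, with $a_i$ the number of elements of $S^*$ missed in pass $i$, and with $\kappa=\lceil\kappa^*\rceil$. Since $\sum_ia_i\le rk^*$ and $q-1\ge\ln q$, we get $J\le\beta_{p,r}k^*+1$. So the output is always correct.

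It remains to bound the samples. Let $D=\sum_\kappa B_\kappa$ and $\mu_i=\sum_e\sigma_i(e)$. Then
\[
\mu_1=w,\qquad \mu_{i+1}\le\mu_i+w\sum_{e\text{ missed in pass }i}\sigma_i(e).
\]
Condition on the passes before pass $i$. Let $F_e$ be the event that greedy phase $i$, run on $R_i\cup\{e\}$, would add $e$ to some $S_\kappa$. This event is independent of whether $e\in R_i$. If it fails, the runs on $R_i\cup\{e\}$ and on $R_i$ coincide, and $e$ is not missed. Therefore
\[
\sigma_i(e)\Pr[e\text{ is missed in pass }i]\le\Pr[e\in R_i\text{ and }F_e]=\Pr[e\text{ is added in greedy phase }i].
\]
There are at most $D$ additions in total, so $\E|R_i|=\E\mu_i\le w(1+D)$ for all $i$. We abort if a sample grows beyond $3pw(1+D)$ elements. By Markov's inequality, this has probability at most $1/3$.
\end{proof}

\paragraph{Remarks.}
The table in the introduction follows by fixing $k$ in the lower bounds and letting $m\to\infty$. For one pass, the optimal ratio is $1/\eps-1$. For $p\ge2$, Theorem~\ref{thm:alg}(b) with $r=p-1$ stores $O_{p,\eps}(K^2m^{1/p})$ elements and has ratio $\beta_p-(q-1-\ln q)<\beta_p$. So neither the ratio nor the exponent of $m$ in Theorem~\ref{thm:exact} can be improved.

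\section{Lower Bound}\label{sec:lb}

The hard stream has $k$ blocks, each holding one optimal set among many decoys. In the one-pass construction of~\cite{FNSZ23}, a decoy is a random subset of the points that the earlier optimal sets leave uncovered. In such an instance, $x$ decoys per block leave about a $1/(1+x)$ fraction of the points uncovered. We superpose $p$ instances of this kind on $p$ different scales, so that the decoys of scale $i$ can be recognized only from pass $i$ on. Taking $x_i$ decoys per block from scale $i$ then leaves about $\prod_i1/(1+x_i)$ uncovered. If $\sum_ix_i=\beta$, this is at least $(1+\beta/p)^{-p}$, which equals $\eps$ exactly when $\beta=\beta_p$.

Section~\ref{sec:game} gives a general way to hide sets for $p$ passes. Section~\ref{sec:red} turns it into a memory bound for covering, and Sections~\ref{sec:exact} and~\ref{sec:all} supply the constructions.

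\subsection{Multi-Player Hidden Path Problem}\label{sec:game}

Think of player $j$ as holding block $j$ and forwarding the memory state once per pass. A \emph{stage} is a pair $(i,j)\in[p]\times[k]$ of a pass and a block. Stages are ordered lexicographically, which is their order in time. We first describe the behavior of a single point of the universe.

\begin{definition}
A \emph{gadget} consists of random variables $Y_{i,j}\in\{0,1\}$ for $(i,j)\in[p+1]\times[k]$, and a constant $\theta_{i,j}\in(0,1]$ for each stage, such that
\begin{enumerate}
\item[(G1)] $Y_{p+1,j}=1$ for at least one $j$;
\item[(G2)] $\Pr\big[Y_{i+1,j}=1\mid(Y_v)_{v\le(i,j)}\big]=\theta_{i,j}Y_{i,j}$ for every stage $(i,j)$.
\end{enumerate}
A \emph{design} is a list of $T$ gadgets $(Y^t,\theta^t)_{t\in[T]}$ with the same $p$ and $k$. A stage $(i,j)$ is \emph{active} if $\theta^t_{i,j}<1$ for some $t$. The \emph{depth} of the design is the largest number of active stages in one block.
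\end{definition}

A gadget may leave a block $j$ \emph{unused}, meaning that $Y_{i,j}=0$ and $\theta_{i,j}=1$ for all $i$.

Given a design of depth at most $r$ and integers $N\ge2$ and $n$, we draw a stream of at most $kN^r$ subsets of $[n]$ as follows.
\begin{enumerate}
\item Each point $\omega\in[n]$ independently draws a uniform \emph{class} $t(\omega)\in[T]$ and a copy $Y(\omega)$ of gadget $t(\omega)$. Let $U_{i,j}=\{\omega:Y_{i,j}(\omega)=1\}$.
\item Player $j$ has a rooted tree with levels $1,\dots,p+1$, the root being at level $1$. A node at level $i\le p$ has $N$ children if $(i,j)$ is active, and one child otherwise. In each tree, draw an independent uniform root-to-leaf path, and label its node at level $i$ with $U_{i,j}$.
\item Label the other nodes from the top down. A node at level $i+1$ keeps each point $\omega$ of its parent's label independently with probability $\theta^{t(\omega)}_{i,j}$.
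\item If $(p,j)$ is active, the leaf at the end of path $j$ is called \emph{hidden}, and the label of every leaf of tree $j$ also includes a \emph{flag}. All hidden leaves have the same flag $b$, a fair bit. All other flags are independent fair bits.
\item Block $j$ lists the sets at the leaves of tree $j$ in a fixed order, with $\emptyset$ in place of every set whose flag is $0$.
\end{enumerate}

Let $\xi$ consist of $b$ and, for each hidden leaf, its index in $[N]$ among its siblings. The next lemma says that $p$ passes reveal almost nothing about $\xi$. It takes the place of the pointer jumping bound of~\cite{CCM08} that is used in~\cite{CW16,NBE16}.

\begin{lemma}\label{lem:hide}
Let $\Pi$ be the final state of a deterministic $p$-pass algorithm with $M$ bits on this stream. Then $(\Pi,\xi)$ is within total variation distance $kp\sqrt{pM/N}$ of a pair whose second component is uniform and independent of the first.
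\end{lemma}

\begin{proof}
It suffices to prove this for every fixed choice of the classes. Let $X_j$ be the labeled tree of player $j$, without any marking of the path, and let $\nu_j$ be the joint law of $X_j$ and path $j$. For $i\in[p+1]$, let $W_{i,j}$ consist of the first $i$ nodes of path $j$ and their labels. Write $W$ for the collection of all $W_{i,j}$. We use three facts.
\begin{enumerate}
\item[(F1)] For each stage $(i,j)$, the law of $W_{i+1,j}$ given $(W_v)_{v\le(i,j)}$ is $\nu_j(\cdot\mid W_{i,j})$.
\item[(F2)] Under $\nu_j$, all non-root labels are generated from their parents by the rule of step~3, with independent fair flags, and the path is independent of $X_j$.
\item[(F3)] Given $W$, the trees $X_j$ are independent, with laws $\nu_j(\cdot\mid W_{p+1,j})$.
\end{enumerate}
Indeed, given $(W_v)_{v\le(i,j)}$, the next node of path $j$ is a uniform child. By (G2) and the independence of the points, its set is distributed as in step~3. Its flag, if it has one, is an independent fair bit, because $b$ does not occur in $W_v$ for any stage $v$. This gives (F1) and (F2). Fact (F3) holds by construction.

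\emph{Step 1: the law of the transcript.}
A transcript $\pi=(\pi_v)_v$ lists the memory state after each stage. Let $C_{i,j}=C_{i,j}(\pi)$ be the set of labeled trees whose block, for every $l\le i$, takes the algorithm in pass $l$ from the state preceding $\pi_{l,j}$ to $\pi_{l,j}$. It depends only on $(\pi_v)_{v\le(i,j)}$, and $C_{0,j}$ contains all trees. Let $P$ be the true law of $(W,\pi)$. By (F3),
\begin{equation}\label{eq:rect}
P(\pi\mid W)=\prod_{j=1}^k\nu_j(C_{p,j}\mid W_{p+1,j}).
\end{equation}

\emph{Step 2: a simulated transcript.}
Define a second law $\widetilde P$ of $(W,\pi)$, with expectation $\widetilde\E$. Draw $W$ as under $P$. Then draw the states in order, choosing $\pi_{i,j}$ with probability
\[
\alpha_{i,j}=\frac{\nu_j(C_{i,j}\mid W_{i,j})}{\nu_j(C_{i-1,j}\mid W_{i,j})}.
\]
These probabilities sum to one, because the sets $C_{i,j}$ partition $C_{i-1,j}$ as $\pi_{i,j}$ varies. If the denominator is zero, choose a fixed state and set $\alpha_{i,j}=1$. Under $\widetilde P$, the states up to stage $(i,j)$ depend on $W$ only through $(W_v)_{v\le(i,j)}$. In particular, $\xi$ is uniform and independent of the transcript. It remains to bound the distance between $P$ and $\widetilde P$.

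Define
\[
\rho_{i,j}=\frac{\nu_j(C_{i,j}\mid W_{i+1,j})}{\nu_j(C_{i,j}\mid W_{i,j})},
\]
with $\rho_{i,j}=0$ if the denominator is zero. In both ratios, a zero denominator forces a zero numerator. So on the support of $\widetilde P$, telescoping gives
\begin{equation}\label{eq:tele}
\nu_j(C_{i,j}\mid W_{i,j})=\prod_{l\le i}\alpha_{l,j}\prod_{l<i}\rho_{l,j},\qquad
\nu_j(C_{p,j}\mid W_{p+1,j})=\prod_{l\le p}\alpha_{l,j}\rho_{l,j}.
\end{equation}
By~\eqref{eq:rect}, we have $P/\widetilde P=\prod_{i,j}\rho_{i,j}$ on this support. Put $\bar\rho_{i,j}=\min\{1,\rho_{i,j}\}$ and $A_{i,j}=\prod_{l<i}\bar\rho_{l,j}$. Then
\begin{equation}\label{eq:tv}
d_{\mathrm{TV}}(P,\widetilde P)=\widetilde\E\Big(1-\prod_{i,j}\rho_{i,j}\Big)_+
\le\sum_j\widetilde\E\Big[1-\prod_i\bar\rho_{i,j}\Big]
=\sum_{i,j}\widetilde\E\big[A_{i,j}(1-\bar\rho_{i,j})\big].
\end{equation}

\emph{Step 3: one stage.}
Fix a stage $(i,j)$ and condition on the history $H=(W_v,\pi_v)_{v\le(i,j)}$. It determines $C=C_{i,j}$, $A=A_{i,j}$ and $\gamma=\nu_j(C\mid W_{i,j})$. Histories with $A=0$ contribute nothing to~\eqref{eq:tv}, so assume $A>0$. By~\eqref{eq:tele},
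\begin{equation}\label{eq:gamma}
\gamma\ge A\prod_{l\le i}\alpha_{l,j}>0 .
\end{equation}
By (F1) and the definition of $\widetilde P$, the law of $W_{i+1,j}$ given $H$ is $\nu_j(\cdot\mid W_{i,j})$. By Bayes' rule, $\rho_{i,j}$ is the density, with respect to this law, of the law of $W_{i+1,j}$ under $\nu_j(\cdot\mid W_{i,j},\,X_j\in C)$. Hence $\widetilde\E[1-\bar\rho_{i,j}\mid H]$ is the total variation distance between these two laws.

If the stage is not active, $W_{i,j}$ determines $W_{i+1,j}$ and the distance is zero. Otherwise we use a standard information inequality, as in~\cite{Raz98}. By (F2), under $\nu_j(\cdot\mid W_{i,j})$ the labels of the $N$ children of the current node are independent with a common law $\Lambda$, and the next step of the path is uniform and independent of $X_j$. Let $\Lambda_a$ be the law of the label of child $a$ after conditioning on $X_j\in C$. This conditioning multiplies probabilities by at most $1/\gamma$. Relative entropy with respect to a product measure is superadditive, so $\sum_a\mathrm{KL}(\Lambda_a\|\Lambda)\le\ln(1/\gamma)$. Pinsker's and Jensen's inequalities give
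\[
\widetilde\E[1-\bar\rho_{i,j}\mid H]=\frac1N\sum_{a=1}^Nd_{\mathrm{TV}}(\Lambda_a,\Lambda)\le\sqrt{\frac{\ln(1/\gamma)}{2N}} .
\]
Since $A\le1$ and $A^2\ln(1/A)\le1$, inequality~\eqref{eq:gamma} yields $A^2\ln(1/\gamma)\le1+\sum_{l\le i}\ln(1/\alpha_{l,j})$. Also $\widetilde\E\ln(1/\alpha_{l,j})\le M\ln2$, as this is a conditional entropy of a state with at most $2^M$ values. By Jensen's inequality again,
\[
\widetilde\E\big[A_{i,j}(1-\bar\rho_{i,j})\big]\le\sqrt{\frac{1+pM\ln2}{2N}}\le\sqrt{\frac{pM}{N}} .
\]
Summing over the $kp$ stages in~\eqref{eq:tv} completes the proof.
\end{proof}

\subsection{Reduction to Submodular Cover}\label{sec:red}

For a design, a stage $(i,j)$ and an integer $s\ge1$, define
\[
\lambda^t_{i,j}=Y^t_{i,j}\prod_{l=i}^p\theta^t_{l,j},\qquad
u(s)=\min_{v_1,\dots,v_s}\ \frac1T\sum_{t=1}^T\E\prod_{a=1}^s\big(1-\lambda^t_{v_a}\big).
\]
The minimum is over all lists of $s$ stages, with repetitions allowed. We will see that $u(s)$ bounds the fraction of points left uncovered by $s$ leaves that are not hidden.

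\begin{proposition}\label{prop:red}
Take a design of depth at most $r$, and let $0<u\le u(s)$, $\eta\in(0,1)$, $N\ge10s$ and
\begin{equation}\label{eq:n}
n\ge\frac{2\,(s\ln(kN^r)+5)}{\eta^2u}.
\end{equation}
Call a family of at most $s$ sets of a stream \emph{good} if it leaves at most $(1-\eta)un$ points of $[n]$ uncovered. Suppose that a $p$-pass algorithm solves one of the following tasks with probability at least $2/3$ on streams of at most $kN^r$ sets:
\begin{enumerate}
\item[(i)] find a good family, given that $k$ of the sets cover $[n]$;
\item[(ii)] distinguish streams in which $k$ sets cover $[n]$ from streams with no good family.
\end{enumerate}
Then it uses at least $N/(50k^2p^3)$ bits.
\end{proposition}

\begin{proof}
Draw the stream of Section~\ref{sec:game}. If $b=1$, it contains the sets $U_{p+1,j}$, and these cover $[n]$ by (G1). We claim that, with probability at least $0.99$, every good family contains a hidden leaf whose flag is $1$.

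Condition on the paths and fix a list of $s$ leaves that are not hidden. Assign to a leaf of tree $j$ the stage $(i,j)$, where $i\le p$ is the largest level at which it has an ancestor on the path. Fix a point $\omega$, and condition on its class $t$ and on $Y(\omega)$. The label of the leaf then contains $\omega$ with probability $\lambda^t_{i,j}$. This also holds for a non-hidden leaf at the end of its path, because then $(p,j)$ is not active and $Y_{p+1,j}=Y_{p,j}$.

The events that the labels avoid $\omega$ are decreasing in the independent coins of step~3. Harris' inequality~\cite{Har60} states that decreasing events in a product space are positively correlated. So $\omega$ avoids all $s$ labels with conditional probability at least $\prod_a(1-\lambda^t_{v_a})$, where $v_1,\dots,v_s$ are the assigned stages. Averaging over $t$ and $Y(\omega)$, this probability is at least $u$. The points are independent. By the Chernoff bound, the list leaves at most $(1-\eta)un$ points uncovered with probability at most $\exp(-\eta^2un/2)$. By~\eqref{eq:n}, a union bound over the at most $(kN^r)^s$ lists gives failure probability at most $\ee^{-5}<0.01$. Leaves with flag $0$ contribute only empty sets, so the claim follows.

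An algorithm for (i) therefore outputs at most $s$ positions that include a hidden leaf with probability at least $\frac12\cdot\frac23-0.01>0.32$. If $\xi$ were uniform and independent of the final state, this probability would be at most $s/N\le0.1$. An algorithm for (ii) guesses $b$ with probability at least $\frac23\cdot0.99=0.66$, against $1/2$ under independence. In either case, fix the random bits of the algorithm so that the probability does not decrease. Lemma~\ref{lem:hide} gives $kp\sqrt{pM/N}\ge0.15$, and hence $M\ge N/(50k^2p^3)$.
\end{proof}

In the two main designs below, the $T$ gadgets are shifts of one another and share a probability space. To bound $u(s)$ we use the AM--GM inequality in the form
\begin{equation}\label{eq:amgm}
\frac1T\sum_{t=1}^T\prod_{a=1}^s(1-\lambda^t_{v_a})\ \ge\ \prod_{a=1}^s\Big(\prod_{t=1}^T(1-\lambda^t_{v_a})\Big)^{1/T}.
\end{equation}

\subsection{The exact lower bound for the Submodular Cover Problem}\label{sec:exact}

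\begin{lemma}\label{lem:scales}
For all integers $L\ge2$ and $T\ge1$ there is a design with $k=T+L^p-1$ such that, whenever $1+s/T\le L$,
\[
u(s)\ge\Big(1-\frac{1+s/T}{L}\Big)^p\Big(1+\frac{s}{pT}\Big)^{-p}.
\]
\end{lemma}

\begin{proof}
Write each $d\in\mathcal D=\{0,\dots,L^p-1\}$ in base $L$ as $d_1\cdots d_p$, with $d_1$ most significant. For $i\in[p]$ let
\[
I_i(d)=\{g\in\mathcal D:\ g_l=d_l\text{ for all }l<i,\ \text{and }g_i\ge d_i\},\qquad I_{p+1}(d)=\{d\}.
\]
Then $I_1(d)\supseteq\dots\supseteq I_{p+1}(d)$, and $|I_i(d)|=(L-d_i)L^{p-i}$ for $i\le p$. Let $G$ be uniform in $\mathcal D$. Gadget $t$ uses the blocks $j=t+d$ with $d\in\mathcal D$, and sets
\[
Y^t_{i,t+d}=\one[G\in I_i(d)],\qquad\theta^t_{i,t+d}=\frac{|I_{i+1}(d)|}{|I_i(d)|},\qquad\text{so that}\quad
\lambda^t_{i,t+d}=\frac{\one[G\in I_i(d)]}{|I_i(d)|}.
\]

Property (G1) holds with $j=t+G$. For (G2), we check that if $(i',d')\le(i,d)$ and $i\le p$, then $I_{i'}(d')$ either contains $I_i(d)$ or is disjoint from it. If $i'<i$, membership in $I_{i'}(d')$ depends only on the first $i-1$ digits, which are constant on $I_i(d)$. Now let $i'=i$ and $d'\le d$. If $d'$ and $d$ differ in one of their first $i-1$ digits, the two sets are disjoint. Otherwise $d'_i\le d_i$, and $I_i(d')\supseteq I_i(d)$. Consequently, when $Y^t_{i,t+d}=1$, the variable $G$ is uniform on $I_i(d)$ given all the variables up to this stage. When $Y^t_{i,t+d}=0$, also $Y^t_{i+1,t+d}=0$. This proves (G2).

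Fix $G$ and a stage $(i,j)$. As $t$ varies, $d=j-t$ takes each value at most once. The $d$ with $G\in I_i(d)$ have $d_i\in\{0,\dots,G_i\}$, and there are $L^{p-i}$ of them for each such digit. By Bernoulli's inequality,
\[
\prod_{t=1}^T(1-\lambda^t_{i,j})\ge\prod_{c=0}^{G_i}\Big(1-\frac1{(L-c)L^{p-i}}\Big)^{L^{p-i}}
\ge\prod_{c=0}^{G_i}\Big(1-\frac1{L-c}\Big)=\frac{L-1-G_i}{L}.
\]
Now take a list of $s$ stages, of which $x_iT$ belong to pass $i$, so that $\sum_ix_i=s/T$. The digits of $G$ are independent and uniform. Taking expectations in~\eqref{eq:amgm}, with $0^0=1$, we obtain
\[
\frac1T\sum_t\E\prod_a(1-\lambda^t_{v_a})\ \ge\ \prod_{i=1}^p\frac1L\sum_{c=0}^{L-1}\Big(\frac cL\Big)^{x_i}.
\]
The $i$th factor is at least
\[
\int_0^1z^{x_i}\,dz-\frac1L=\frac1{1+x_i}-\frac1L\ge\frac1{1+x_i}\Big(1-\frac{1+s/T}{L}\Big).
\]
Finally, $\prod_i(1+x_i)\le(1+s/(pT))^p$ by the AM--GM inequality.
\end{proof}

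\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The hypothesis says that $(1+\beta/p)^{-p}>\eps$. Fix an integer $L>1+\beta$ and a real $u$ with
\[
\eps<u<\Big(1-\frac{1+\beta}L\Big)^p\Big(1+\frac\beta p\Big)^{-p}.
\]
Use Lemma~\ref{lem:scales} with $T=k-L^p+1$ and $s=\lfloor\beta k\rfloor+2$. Since $s/T\to\beta$ as $k\to\infty$, we have $u(s)\ge u$ for all large $k$. The design has depth at most $r=p$.

Let $N=\lfloor(m/k)^{1/r}\rfloor$ and $\eta=1-\eps/u$. We may assume that $(m/k)^{1/r}\ge100k^2p^3$, since otherwise there is nothing to prove. Then $N\ge\frac12(m/k)^{1/r}$, and $N\ge10s$ for large $k$. Let $n=O(k\log m)$ be the least integer satisfying~\eqref{eq:n}. Set $Q=n$ and pad the stream with empty sets to length $m$. A $(1-\eps,\beta)$-approximation now solves task (i) of Proposition~\ref{prop:red}, which gives the stated bound.
\end{proof}

\subsection{Lower bound for larger memory}\label{sec:all}

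Larger memory bounds need shallower trees, so each block may be active in only $r$ of the passes.

\begin{lemma}\label{lem:chain}
For all $r\in[p]$, $T\ge1$ and $0<h\le1/4$ there is a design of depth at most $r$ with $k=\lceil p/r\rceil(T+r-1)+1$ and $u(s)\ge h^p\exp(-4hs/T)$ for all $s$.
\end{lemma}

\begin{proof}
Split $[p]$ into $\lceil p/r\rceil$ intervals of length at most $r$, called epochs. For $c\in[p]$, let $a(c)$ be the first index in the epoch of $c$. Let $Z_1,\dots,Z_p$ be independent bits with $\Pr[Z_l=1]=h$, and let $Z_{p+1}=0$. We define $p+1$ \emph{pieces}, each giving the variables and constants of one block. Piece $0$ has $Y_i=1-Z_1$ and $\theta_i=1$ for all $i$. Piece $c\in[p]$ has
\[
Y_i=\begin{cases}\prod_{a(c)\le l<i}Z_l&\text{if }i\le c,\\[2pt] Z_{a(c)}\cdots Z_c\,(1-Z_{c+1})&\text{if }i>c,\end{cases}
\qquad
\theta_i=\begin{cases}h&\text{if }a(c)\le i<c,\\ h\Pr[Z_{c+1}=0]&\text{if }i=c,\\ 1&\text{otherwise,}\end{cases}
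\]
where an empty product equals $1$.

Give each epoch $T+r-1$ consecutive blocks, with later epochs placed earlier in the stream, and give the last block to piece $0$. In gadget $t$, the pieces of an epoch occupy consecutive blocks in decreasing order of $c$, starting at the $t$th block of that epoch. All other blocks are unused. A block can be active only in the passes of its epoch, so the depth is at most $r$.

For (G1), take the piece $c$ equal to the number of leading ones in $Z_1,\dots,Z_p$. For (G2), consider piece $c$ in pass $i$. If $c<i$, then $Y_{i+1}=Y_i$ and $\theta_i=1$. Suppose that $c\ge i$. The variables of earlier passes depend only on $Z_1,\dots,Z_{i-1}$. So do the variables of pass $i$ up to this block, because they belong to pieces $c'\ge c\ge i$. Moreover, $Y_{i+1}$ equals $Y_i$ times one of $1$, $Z_i$ and $Z_i(1-Z_{i+1})$. This factor has mean $\theta_i$ and is independent of $Z_1,\dots,Z_{i-1}$, which proves (G2).

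Consider the event $Z_1=\dots=Z_p=1$, of probability $h^p$. On this event, in pass $i$, a piece $c<i$ has $\lambda=0$, and a piece $c\ge i$ has $\lambda\le h^{c-\max\{i,a(c)\}+1}$. As $t$ varies, a fixed block other than the last holds distinct pieces of a single epoch. So every stage $v$ satisfies $\sum_t\lambda^t_v\le h+h^2+\dots\le2h$, and hence
\[
\prod_t(1-\lambda^t_v)\ge1-2h\ge\ee^{-4h}.
\]
The lemma now follows from~\eqref{eq:amgm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $s=\lfloor\beta k\rfloor+2$. By the last paragraph of the proof of Theorem~\ref{thm:exact}, it suffices to find designs with $k$ blocks, depth at most $r$, and $\liminf_{k\to\infty}u(s)>\eps$.

Suppose first that $\beta<\ln(1/\eps)$. Here a random partition suffices, as in~\cite{MV19}. Take a single gadget with $G$ uniform in $[k]$, with $Y_{i,j}=1$ for $i\le p$, and with $Y_{p+1,j}=\one[G=j]$. Set $\theta_{p,j}=1/k$ and $\theta_{i,j}=1$ for $i<p$. The depth is $1$, and $u(s)=(1-1/k)^s\to\ee^{-\beta}>\eps$.

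Now suppose that $\beta\ge\ln(1/\eps)=p\ln q$. Then $50p\ln q\le\beta_{p,r}\le p(q-1)$. Since $\ln q\ge(q-1)/q$, this forces $q\ge50$. Also $50\beta\le\beta_{p,r}\le rq+\beta$, so $\beta\le rq/49$. Apply Lemma~\ref{lem:chain} with $h=6/q$ and the largest $T$ that fits into $k$ blocks, leaving any remaining blocks unused. As $k\to\infty$,
\[
\frac{4hs}T\to4h\beta\Big\lceil\frac pr\Big\rceil\le\frac{24}q\cdot\frac{rq}{49}\cdot\frac{2p}r<p .
\]
Hence $u(s)\ge(6/(\ee q))^p\ge2\eps$ for all large $k$.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Submodular maximization and maximum coverage}

\begin{corollary}\label{cor:max}
Fix $p\ge1$ and $1-(p/(p+1))^p<\alpha<1$, and let $k$ be sufficiently large. Suppose that a $p$-pass algorithm selects $k$ out of $m$ sets and, with probability at least $2/3$, covers at least $\alpha$ times as many points as the best $k$ sets. Then it uses at least $(m/k)^{1/p}/(100k^2p^3)$ bits, even on $O(k\log m)$ points.
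\end{corollary}

\begin{proof}
For $\eps=1-\alpha$ we have $\beta_p>1$. The algorithm solves task (i) in the proof of Theorem~\ref{thm:exact} with $\beta=1$.
\end{proof}

Thus the $p$-pass algorithm of~\cite{NTM18} has the optimal ratio, for every $p$, among all algorithms with $\mathrm{poly}(k,\log m)$ memory. The optimal ratios are $1/2$, $5/9$, $37/64$, and so on.

\subsection{Semi-streaming set cover}

A semi-streaming algorithm for Set Cover on $n$ points uses $n\cdot\mathrm{poly}(\log n,\log m)$ bits.

\begin{corollary}\label{cor:sc}
Let $n$ be sufficiently large, and let $p\ge1$ be such that $x=\lfloor\frac1{33}(n/\ln n)^{1/(p+1)}\rfloor\ge1$. Every $p$-pass algorithm that finds a $(px/2)$-approximate set cover with probability at least $2/3$ uses more than $n^2$ bits, even on streams with $\log m=O(\log^2n)$.
\end{corollary}

\begin{proof}
Note that $p\le\ln n$. Use Lemma~\ref{lem:chain} with $r=T=p$ and $h=1/(4x)$, so that $k=2p$. For $s=p^2x$ we get $u(s)\ge(4\ee x)^{-p}\ge u:=(11x)^{-p}$. Take $N=n^3$ and $\eta=1/2$. For large $n$ we have $N\ge10s$ and $s\ln(kN^p)+5\le4ps\ln n$. Since $p^3\le3^p$, the right side of~\eqref{eq:n} is at most
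\[
32\,p^3\,11^px^{p+1}\ln n\le(33x)^{p+1}\ln n\le n .
\]
If $k$ sets cover $[n]$, the algorithm returns a cover with at most $kpx/2=s$ sets. By Proposition~\ref{prop:red}, it uses at least $n^3/(200p^5)>n^2$ bits. The stream has at most $2p\,n^{3p}$ sets.
\end{proof}

So for an absolute constant $c>0$ and all $p\le c\ln n$, the best semi-streaming ratio is $\Omega\big(p\,(n/\ln n)^{1/(p+1)}\big)$. For constant $p$, the lower bound of~\cite{CW16} is stronger. For $\ln\ln n\le p\le c\ln n$, our bound matches their $(p+1)n^{1/(p+1)}$-approximation up to an absolute constant, which removes their gap of $p^3$. Taking $p=\lfloor\delta\ln n\rfloor$ for a small $\delta>0$ gives the ratio $\Omega(\delta\,\ee^{1/(2\delta)}\ln n)$. Hence an $O(\log n)$-approximation needs $\Omega(\log n)$ passes. This is tight, and it improves the bound $\Omega(\log n/\log\log n)$ of~\cite{CW16}.

\section{Conclusion}

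For every number of passes $p$ and every $\eps$, the optimal ratio for streaming submodular cover in small memory is $p(\eps^{-1/p}-1)$. It remains optimal until the memory reaches the order of $m^{1/p}$, and beyond that point sampling does strictly better. For memory between $m^{1/(r+1)}$ and $m^{1/r}$ with $r<p$, we have determined the ratio only up to a factor of $50$, and its exact value remains open.

\end{document}
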